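\documentclass[10pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,a4wide}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand\RR{\mathbb R}
\newcommand\del{\partial}
\newcommand\eps{\epsilon}
\newcommand\ub{\mathbf u}
\newcommand\uh{\widehat{\mathbf u}}
\newcommand\Acal{\mathcal A}
\newcommand\Ecal{\mathcal E}
\newcommand\Pcal{\mathcal P}
\newcommand\Ps{\mathsf P}
\newcommand\Ds{\mathsf D}
\newcommand{\jap}[1]{\langle #1\rangle}

\begin{document}

\title{Instability of Minkowski spacetime\\ for self-gravitating massive fields with slow spatial decay}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the Einstein equations coupled to a real massive scalar field, and prove that Minkowski spacetime is nonlinearly unstable when perturbations are measured against any power law slower than the Schwarzschild rate $1/r$. For every $\lambda<1$ and $\eps>0$, we construct smooth data at rest, with $|\del^j(\bar g-\delta)|\leq\eps\jap r^{-\lambda-j}$ and $|\del^j\phi|\leq\eps\jap r^{-1-\lambda/2-j}$ up to any prescribed order, whose development contains a trapped sphere. Hence the vacuum stability theorems of Bieri and Shen do not extend to massive fields. The collapse persists under perturbations without symmetry. The new ingredient is a description of the field, to all orders, along a collapsing dust cloud, which remains valid from the weak-field regime until a trapped sphere has formed.
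\end{abstract}

\section{Introduction}

\paragraph{Aim of this paper.}
The global theory of self-gravitating massive fields trades decay in space for decay in time. For the wave-Klein-Gordon model of \cite{LM16,Wang}, LeFloch, Oliver, and Tsutsumi \cite{LOT} made this exchange quantitative: stronger spatial weights on the data give almost bounded energies. For the Einstein equations, which motivate that model, the stability of Minkowski spacetime was proved by LeFloch and Ma \cite{LM18} and Wang \cite{Wang} for matter supported in a fixed ball, and by Ionescu and Pausader \cite{IP} and LeFloch and Ma \cite{LM24} for non-compact data. The last work admits slowly decaying metrics, but in all of them the scalar field is small in $L^2$ with a growing weight.

In vacuum, very little decay is needed. After Christodoulou and Klainerman \cite{CK}, Bieri \cite{Bieri} proved stability for perturbations of size $\eps\jap r^{-\lambda}$ with $\lambda>1/2$. Shen reached all $\lambda>0$ in \cite{Shen1} and treated the borderline case in \cite{Shen2}. One would like to know whether massive fields enjoy a similar theory. We show that they do not, {\sl for any $\lambda<1$}, and that the obstruction is gravitational collapse: arbitrarily small data form trapped surfaces.

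\paragraph{The system of interest.}
The unknowns are a Lorentzian metric $g$ in dimension $3+1$ and a real function $\phi$, with
\begin{equation}\label{EKG}
\mathrm{Ric}_g=2\,d\phi\otimes d\phi+2U(\phi)\,g,\qquad \Box_g\phi=U'(\phi),\qquad U(\phi)=\tfrac12\phi^2+O(\phi^3).
\end{equation}
Our units are such that $4\pi G=1$ and the mass of the field is $1$. The potential $U$ is an arbitrary smooth function with this expansion at $0$, as in \cite{LM24}. The Einstein-Klein-Gordon system is the case $U=\phi^2/2$.

\paragraph{Earlier work on gravitational collapse.}
Christodoulou proved the formation of trapped surfaces for massless scalar fields \cite{Chr91} and in vacuum \cite{Chr09}; see \cite{LY} for Cauchy data. The mechanism there is the focusing of concentrated incoming radiation. Pressureless dust, on the other hand, collapses from rest however dilute it is \cite{OS,Tolman}. The closest rigorous result we know is by Andr\'easson and Rein \cite{AR}, who approximate dust collapse by a collisionless gas. A gas can be taken as cold as one wishes, whereas the dispersion of a scalar field is dictated by its mass and its profile. This dispersion can balance gravity, as it does in boson stars \cite{BW}.

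That wide configurations of a massive field behave like dust was observed by Gon\c calves and Moss \cite{GM}, through a formal WKB analysis and numerics. The simulations in \cite{BCG,OCP} explore the threshold of collapse, and Okawa, Cardoso, and Pani \cite{OCP} ask whether the mass term makes Minkowski spacetime unstable. They find dispersion for small amplitude at fixed width. To our knowledge, collapse from weak-field data had not been proved for \eqref{EKG}.

\paragraph{Ingredients of the proof.}
Our data describe a cloud of radius $R$ whose mass is a small power of $R$. Its free-fall time is much longer than $R$, so causality does not shield the center from the edge. Moreover, the collapse amplifies errors by a power of $R$, and when $\lambda$ is close to $1$ this loss exceeds the accuracy of the dust approximation. We overcome these difficulties with
\begin{itemize}
\item[(i)] a {\sl profile} which is constant in a core and departs from that constant like a high power of the radius, so that no thin layer forms;
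\item[(ii)] a {\sl weight} which bounds all dispersive and oscillatory corrections and grows exactly like the unstable mode of the collapse, and which leads to approximate solutions of arbitrary order;
\item[(iii)] an {\sl energy estimate} with only polynomial loss, obtained by using proper time together with the areal radius.
\end{itemize}
The profile is a flatter version of the one in Penston's cold collapse \cite{Penston}. Following a high-order approximate solution with a rough energy estimate is a scheme we borrow from Grenier \cite{Grenier}. A first-order hyperbolic form of the vacuum equations in geodesic slicing appears in \cite{FS}.

\paragraph{Notation and outline.}
Our solutions depend on an integer $n$ and a large parameter $\mu$. The constants in $\lesssim$ and $\approx$ may depend on $U$, $n$, a fixed cutoff, and the number of derivatives taken, but never on $\mu$. The symbol $o(1)$ refers to $\mu\to+\infty$, and $\jap x=(1+|x|^2)^{1/2}$.

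The results are stated in Section~\ref{sec2}. Section~\ref{sec3} gives two formulations of the field equations, and Section~\ref{sec4} describes the dust flow. The approximate solutions are built in Section~\ref{sec5}, and the proofs are completed in Section~\ref{sec6}.

\section{Statement of the main results}\label{sec2}

\subsection{Initial data and functional norms}

\paragraph{Data at rest.}
All initial data sets are smooth and defined on $\RR^3$. A data set is {\it time-symmetric} if its second fundamental form and the normal derivative of $\phi$ vanish. It then consists of a Riemannian metric $\bar g$ and a function $\phi_0$ with
\begin{equation}\label{ham}
\mathrm{Scal}(\bar g)=2|d\phi_0|_{\bar g}^2+4U(\phi_0).
\end{equation}
For $0<\lambda<1$ and an integer $K\geq0$, we measure its distance to the Minkowski data by
\begin{equation}\label{norm}
\|(\bar g,\phi_0)\|_{\lambda,K}:=\sum_{|\alpha|\leq K}\sup_{x\in\RR^3}\Big(\jap x^{\lambda+|\alpha|}|\del^\alpha(\bar g-\delta)|+\jap x^{1+\lambda/2+|\alpha|}|\del^\alpha\phi_0|\Big).
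\end{equation}
The two rates are matched by \eqref{ham}, in which $\phi_0^2$ balances two derivatives of $\bar g$.

\paragraph{Classical facts.}
A closed spacelike surface is {\it trapped} if both of its future null expansions are negative. We use three standard results.
\begin{itemize}
\item Every data set has a unique maximal globally hyperbolic development, which inherits its symmetries \cite{CBG,Ringstrom}.
\item {\it Cauchy stability} \cite{HE,Ringstrom}: on a compact part of the development, the solution depends continuously in $C^2$, up to diffeomorphism, on the data in $C^j(B)$, for some integer $j$ and some ball $B$. In particular, trapped surfaces persist.
\item {\it Penrose's theorem} \cite{Penrose}: a spacetime with a non-compact Cauchy hypersurface, a trapped surface, and $\mathrm{Ric}\geq0$ on null vectors is future null geodesically incomplete. The last condition always holds for \eqref{EKG}.
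\end{itemize}

\subsection{Instability of Minkowski spacetime}

\paragraph{Main statement.}

\begin{theorem}[Collapse of arbitrarily small massive fields]\label{thm-main}
Let $\lambda\in(0,1)$, $K\geq0$, and $\eps>0$. There is a time-symmetric, spherically symmetric data set $(\bar g,\phi_0)$ for \eqref{EKG}, with $\phi_0$ compactly supported and
\[
\|(\bar g,\phi_0)\|_{\lambda,K}\leq\eps,
\]
whose maximal development contains a trapped sphere and is future null geodesically incomplete. The same conclusion holds for every data set, with no symmetry assumption, which is close enough to this one in $C^j(B)$, for some integer $j$ and some ball $B$.
\end{theorem}

For $\lambda>1/2$ and $K\geq3$, the metric $\bar g$ satisfies Bieri's smallness condition, which for time-symmetric data concerns $\int\jap x^2|\mathrm{Ric}|^2+\jap x^4|\nabla\mathrm{Ric}|^2$. For large $K$, the function $\phi_0$ is also small in the norm that Lindblad and Rodnianski \cite{LR} impose on a massless field. The instability is thus an effect of the mass term.

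There is no conflict with \cite{IP,LM24}, since our data have large $L^2$ norm and large ADM mass. At the rate $\lambda=1$ the norm \eqref{norm} would control the ADM mass, and our method says nothing about that endpoint or about data of small mass.

\paragraph{Generic collapse.}
In translation-invariant norms, collapse is the typical behavior. Fix $2<q<3$ and consider, in the Fr\'echet space $W^{\infty,q}:=\bigcap_jW^{j,q}(\RR^3)$, the open set
\[
\mathcal B:=\big\{\phi_0\in W^{\infty,q}\ /\ \|\phi_0\|_{W^{3,q}}<\eps_0\big\}.
\]
If $\eps_0$ is small, each $\phi_0\in\mathcal B$ determines a conformally flat solution $\bar g=\psi^4\delta$ of \eqref{ham} with $\psi$ close to $1$; see Section~\ref{sec63}. No symmetry is assumed.

\begin{corollary}\label{cor}
The functions $\phi_0\in\mathcal B$ for which the development of $(\psi^4\delta,\phi_0)$ contains a trapped surface form an open and dense subset of $\mathcal B$.
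\end{corollary}

\subsection{The collapsing solutions}

The data are explicit. Fix an integer $n\geq4$ and a smooth non-decreasing function $\eta$ equal to $0$ on $(-\infty,1]$ and to $1$ on $[2,+\infty)$. For large $\mu$, set
\begin{equation}\label{par}
A:=\mu^{-n-1},\qquad \ell:=\mu^{1+2n/3},\qquad R:=\mu\ell,\qquad T:=\frac\pi2\Big(\frac{3}{2U(A)}\Big)^{1/2},\qquad t_f:=T-\frac\mu{20}.
\end{equation}
These are the amplitude, the radius of the core, the size of the cloud, the free-fall time, and the final time. Note that $T\approx A^{-1}$, $A^2\ell^3=\mu$, and $AR=o(1)$. With $y=|x|$, we define
\begin{equation}\label{data1}
\phi_0:=A\chi(y),\qquad \chi(y):=\big(1-\eta(y/\ell)(y/R)^n\big)\big(1-\eta(4y/R)\big).
\end{equation}
The function $\chi$ is non-increasing, equals $1$ for $y\leq\ell$, and vanishes for $y\geq R/2$. The constraint \eqref{ham} is solved by
\begin{equation}\label{data2}
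\bar g=\frac{dy^2}{\Gamma_0^2}+y^2g_{S^2},\quad \Gamma_0^2=1-\frac{2m_0}y,\quad m_0'=y^2\Big(U(\phi_0)+\frac12\Gamma_0^2(\phi_0')^2\Big),\quad m_0(0)=0.
\end{equation}

\begin{theorem}[Collapse at the free-fall time]\label{thm-expl}
For $n\geq4$ and all sufficiently large $\mu$, the data \eqref{data1}--\eqref{data2} have the following properties.
\begin{itemize}
\item {\bf Smallness.} If $\lambda<(n-3)/(n+3)$, then $\|(\bar g,\phi_0)\|_{\lambda,K}=o(1)$ for every $K$. The ADM mass is $M\approx\mu^4$.
\item {\bf Regularity.} The geodesics normal to the initial slice define a smooth foliation by proper time $t\in[0,t_f]$. The field $\phi$, its first derivatives, and the second fundamental form of the slices are $O((T-t)^{-1})$, and so remain uniformly small.
\item {\bf Collapse.} The slice $t=t_f$ contains a trapped sphere of areal radius $\approx\mu$.
\end{itemize}
\end{theorem}

Theorem~\ref{thm-main} follows by taking first $n$ and then $\mu$ large, and applying Cauchy stability and Penrose's theorem. It remains to prove Theorem~\ref{thm-expl} and Corollary~\ref{cor}.

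\section{The field equations in geodesic slicing}\label{sec3}

\subsection{Comoving formulation}

In Gaussian coordinates the metric is $g=-dt^2+X^2dy^2+r^2g_{S^2}$, with $r=y$ at $t=0$. A dot denotes $\del_t$ at fixed $y$. Following \cite{MS}, we set $D:=X^{-1}\del_y$ and
\[
V:=\dot r,\qquad \Gamma:=Dr,\qquad m:=\frac r2(1+V^2-\Gamma^2),\qquad \Pi:=\dot\phi,\qquad P:=D\phi,
\]
\[
\rho:=\tfrac12(\Pi^2+P^2)+U(\phi),\qquad p:=\tfrac12(\Pi^2+P^2)-U(\phi).
\]
The principal curvatures of the slices are $h:=\dot X/X$ and $k:=V/r$, and the null expansions of the symmetry spheres are $2(V\pm\Gamma)/r$. The Einstein equations give the Hessian of $r$ on the quotient by rotations:
\[
\dot V=-\frac m{r^2}-rp,\qquad \dot\Gamma=-r\Pi P,\qquad D\Gamma=hV+\frac m{r^2}-r\rho .
\]
As long as $\Gamma>0$ we have $X=r_y/\Gamma$, and we obtain a closed system for $(r,V,m,\Gamma,\phi,\Pi)$:
\begin{equation}\label{lag}
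\begin{aligned}
\dot r&=V, & \dot V&=-m/r^2-rp,\\
\dot m&=r^2(\Gamma\Pi P-pV),\qquad & \dot\Gamma&=-r\Pi P,\\
\dot\phi&=\Pi, & \dot\Pi&=DP+2\Gamma P/r-(h+2k)\Pi-U'(\phi),
\end{aligned}
\end{equation}
in which
\begin{equation}\label{defs}
D=\frac\Gamma{r_y}\del_y,\qquad P=D\phi,\qquad k=\frac Vr,\qquad h=\frac{V_y}{r_y}+\frac{r\Pi P}\Gamma .
\end{equation}
For solutions of \eqref{EKG}, the two constraint functions
\[
C_1:=1+V^2-\Gamma^2-\frac{2m}r,\qquad C_2:=Dm-r^2(\rho\Gamma-V\Pi P)
\]
vanish. The next lemma is proved in Appendix~\ref{app}.

\begin{lemma}[Identities for the constraints]\label{lem-id}
Every solution of \eqref{lag}--\eqref{defs} with $r,r_y,\Gamma>0$ satisfies
\begin{gather}
\dot C_1=0,\qquad \del_t\Big(\frac{r_y}{\Gamma^2}C_2\Big)=-\frac{r^2\Pi P}{2\Gamma^2}\del_yC_1,\label{id1}\\
\dot P=D\Pi-hP,\qquad \dot h=-h^2+\frac{2m}{r^3}-\Pi^2+P^2-\frac{C_2}{r^2\Gamma}.\label{id2}
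\end{gather}
If \eqref{lag} holds only up to error terms, these identities hold up to linear combinations of the errors and their first derivatives. The coefficients are polynomials in $r^{-1}$, $r_y^{-1}$, $\Gamma^{-1}$, $U(\phi)$, $U'(\phi)$, the unknowns, and their derivatives.
\end{lemma}

\subsection{Areal formulation}

While $\Gamma>0$, we may use Cartesian coordinates $x\in\RR^3$ with $|x|=r$ on each slice. The dot becomes $D_t:=\del_t+k\,x\cdot\nabla$. We introduce
\begin{equation}\label{udef}
\ub:=(k,h,\vec\gamma,\phi,\Pi,\vec P),\qquad \vec\gamma:=\frac{1-\Gamma}{r^2}\,x,\qquad \vec P:=\frac Pr\,x .
\end{equation}
These are smooth at the origin, since $\Gamma$ is a smooth even function equal to $1$ at the center. They determine the metric: the lapse is $1$, the unit normal is $D_t$, and the inverse metric of the slices is $\delta-(1+\Gamma)\,\vec\gamma\otimes x$, where $\Gamma=1-x\cdot\vec\gamma$. By \eqref{lag} and \eqref{id2},
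\begin{equation}\label{eul}
\begin{aligned}
D_tk&=-k^2-W-p, & D_t\phi&=\Pi,\\
D_th&=-h^2+2W-\Pi^2+|\vec P|^2,\qquad & D_t\Pi&=\Gamma\,\nabla\cdot\vec P-(h+2k)\Pi-U'(\phi),\\
D_t\vec\gamma&=\Pi\vec P-k\vec\gamma, & D_t\vec P&=\Gamma\,\nabla\Pi-h\vec P .
\end{aligned}
\end{equation}
Here $W=m/r^3$ is found by integrating $C_2=0$:
\begin{equation}\label{W}
W=\Acal\big[F(x,\ub)\big],\qquad F(x,\ub):=\rho-k\Pi\,\frac{x\cdot\vec P}{1-x\cdot\vec\gamma},\qquad \Acal[F](x):=\int_0^1s^2F(sx)\,ds .
\end{equation}
By Minkowski's inequality, $\|\del^\alpha\Acal F\|_{L^2}\leq\|\del^\alpha F\|_{L^2}\int_0^1s^{|\alpha|+1/2}ds$, so $\Acal$ is bounded on every $H^j(\RR^3)$. The system has the form
\begin{equation}\label{sym}
\del_t\ub+k\,x\cdot\nabla\ub-\Gamma B^i\del_i\ub-B^0\ub=Q(\ub)+\mathbf e\,\Acal[F(x,\ub)],
\end{equation}
where the $B^i$ are constant symmetric matrices, $\mathbf e$ is a constant vector, and $Q$ is smooth with $Q(0)=0$ and $Q'(0)=0$. The mass term is the constant {\sl antisymmetric} matrix $B^0$, which drops out of energy estimates.

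\section{The collapsing dust flow}\label{sec4}

\subsection{Estimates for the initial data}

A dust shell released at radius $y$ around the mass $m_0(y)$ reaches the center at the time $T_*(y)$, where
\[
T_*(y):=\frac\pi2\Big(\frac{y^3}{2m_0(y)}\Big)^{1/2}.
\]
Thus $T_*=T$ for $y\leq\ell$. On the domain $\mathcal D:=\{0\leq t\leq t_f,\ 0<y\leq R\}$ we define the time left to each shell, and our main weight:
\begin{equation}\label{weights}
\sigma:=T_*(y)-t,\qquad f(y):=\mu\big(1+(y/\ell)^n\big),\qquad w:=f/\sigma .
\end{equation}

\begin{lemma}[Data and free-fall time]\label{lem-data}
The first assertion of Theorem~\ref{thm-expl} holds. Moreover $T_*(R)-T\gtrsim T$ and, on $\mathcal D$,
\begin{equation}\label{Tstar}
T_*\approx T,\qquad |(y\del_y)^j(T_*-T)|\lesssim f,\qquad yT_*'\geq-C\mu^{-1}f,\qquad \sigma\approx T-t+f .
\end{equation}
In particular, $w\lesssim1$.
\end{lemma}

\begin{proof}
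1. {\bf Size of the data.} The equation for $m_0$ is linear:
\[
m_0'+y(\phi_0')^2m_0=y^2\big(U(\phi_0)+\tfrac12(\phi_0')^2\big).
\]
We have $0\leq U\lesssim A^2$ on $[0,A]$ and $|(y\del_y)^j\phi_0|\lesssim A$, and $\phi_0'$ is supported in $[\ell,R/2]$. Hence $m_0>0$ for $y>0$, and $|(y\del_y)^jm_0|\lesssim A^2\min(y,R)^3$. In particular $m_0/y\lesssim A^2R^2=o(1)$. In Cartesian coordinates $\bar g=\delta+2m_0y^{-3}\Gamma_0^{-2}\,x\otimes x$, and $m_0y^{-3}=U(A)/3$ for $y\leq\ell$. So $\bar g$ is smooth and
\[
\|(\bar g,\phi_0)\|_{\lambda,K}\lesssim AR^{1+\lambda/2}+A^2R^{2+\lambda}.
\]
By \eqref{par}, the right-hand side tends to zero when $\lambda<(n-3)/(n+3)$.

\smallskip
2. {\bf Free-fall time.} With $d_1:=U(A\chi)/U(A)$ and $d_2:=\Gamma_0^2(\phi_0')^2/(2U(A))$, we have
\[
\frac{T^2}{T_*^2(y)}=\frac{3m_0(y)}{U(A)y^3}=3\int_0^1s^2(d_1+d_2)(sy)\,ds .
\]
The function $d_1$ is non-increasing, $1-d_1\approx1-\chi$, and $d_1\gtrsim1$ for $y\leq R/4$. For $y\leq R$,
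\[
|(y\del_y)^j(1-d_1)|\lesssim(y/R)^n,\qquad |(y\del_y)^jd_2|\lesssim\mu^{-1}(y/R)^n,
\]
and $1-d_1\gtrsim(y/R)^n$ on $[2\ell,R]$. Since $T(y/R)^n\approx\mu(y/\ell)^n$, this gives $M\approx A^2R^3=\mu^4$ and the first three estimates in \eqref{Tstar}. It also gives $T_*-T\gtrsim f$ on $[4\ell,R]$. For $y\leq4\ell$ we have $T_*-T\geq-C$ and $f\approx\mu\lesssim T-t$. The estimate for $\sigma$ follows in both ranges.
\end{proof}

\subsection{The dust solution and the symbol classes}

Let $a(s)$ solve $a''=-\pi^2/(8a^2)$ with $a(0)=1$ and $a'(0)=0$. This is the cycloid $a=(1-\cos\varsigma)/2$, $1-s=(\varsigma-\sin\varsigma)/\pi$, with $0<\varsigma\leq\pi$. It is decreasing, and $a=z\beta(z)$ with $z=(1-s)^{2/3}$, where $\beta$ is smooth and positive on $[0,1]$ and $\beta(0)^3=9\pi^2/16$. The dust solution \cite{Tolman} is
\[
r_0(t,y):=y\,a(t/T_*),\qquad V_0:=\dot r_0,\qquad\text{so that}\quad \dot V_0=-\frac{m_0}{r_0^2},\quad V_0^2=\frac{2m_0}{r_0}-\frac{2m_0}y .
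\]
From now on $z:=(\sigma/T_*)^{2/3}$. We need three dimensionless coefficients:
\begin{equation}\label{coef}
\kappa:=\frac{\sigma V_0}{r_0}=-\frac23\Big(1+\frac{z\beta'(z)}{\beta(z)}\Big),\qquad
\nu:=\frac{\sigma^2m_0}{r_0^3}=\frac{\pi^2}{8\beta(z)^3},\qquad
b:=\frac{y\del_yr_0}{r_0}=1-\kappa\,\frac t{T_*}\,\frac{yT_*'}\sigma .
\end{equation}

The oscillations of the field will be described by an angle $\vartheta\in\RR/2\pi\mathbb Z$. Given a positive weight $\omega$, let $S(\omega)$ be the class of $\mu$-dependent smooth functions $E(t,y,\vartheta)$ such that, on $\mathcal D$,
\[
|\del_t^i\del_y^j\del_\vartheta^lE|\leq C_{ijl}\,\omega\,\sigma^{-i}y^{-j}\qquad\text{for all } i,j,l,
\]
with constants independent of $\mu$. We also set
\[
S^\sharp:=\big\{E\in S(1)\ /\ y\del_yE\in S(w)\big\},\qquad S_j:=\bigcap_{\delta>0}S(\mu^{\delta-j}w)\quad(j\geq1).
\]
The classes $S(1)$ and $S^\sharp$ are algebras, stable under composition with smooth functions. Since $w\lesssim1$, we have $S_1\subset S^\sharp$ and $S_1S_j\subset S_{j+1}$.

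\begin{lemma}[Estimates for the weights]\label{lem-w}
We have $\sigma^{\pm1}\in S(\sigma^{\pm1})$, $r_0^{\pm1}\in S(r_0^{\pm1})$, and $yT_*'/\sigma\in S(w)$. The functions $z,\chi,\kappa,AT_*,\nu,b$ belong to $S^\sharp$ and are independent of $y$ for $y\leq\ell$. The last three are $\approx1$. Finally,
\begin{equation}\label{small}
\frac1\sigma\leq\frac w\mu\quad\text{and}\quad r_0\lesssim\sigma\quad\text{on }\mathcal D,\qquad\qquad \frac\sigma{r_0^2}+\frac1{r_0}\lesssim\frac1\mu\quad\text{on }\mathcal D\cap\{y\geq\ell\}.
\end{equation}
\end{lemma}

\begin{proof}
The symbol estimates follow from \eqref{Tstar}, \eqref{coef}, and $(y/R)^n\lesssim f/T\lesssim w$. Since $\kappa\leq0$, the lower bound for $T_*'$ gives $b\geq1-C/\mu$. The first inequality in \eqref{small} is $f\geq\mu$. Next, $r_0\approx y(\sigma/T)^{2/3}$ and $\ell^3\approx\mu T^2$, so
\[
\Big(\frac{r_0}\sigma\Big)^3\approx\frac\mu\sigma\Big(\frac y\ell\Big)^3\lesssim\frac{(y/\ell)^3}{1+(y/\ell)^n}\lesssim1,\qquad
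\Big(\frac\sigma{r_0^2}\Big)^3\approx\frac1{\mu^2\sigma}\Big(\frac\ell y\Big)^6\lesssim\frac1{\mu^3}\Big(\frac\ell y\Big)^6 .
\]
The bound for $1/r_0$ is the product of these two.
\end{proof}

\subsection{The linearized flow}

For $\xi=(\xi_1,\dots,\xi_5)\in\RR^4\times\mathbb C$, set
\begin{equation}\label{L}
\mathbf L\xi:=\big(\xi_2-\kappa\xi_1,\ \ 2\nu\xi_1-(1+\kappa)\xi_2-\nu\xi_3,\ \ 0,\ \ -(1+\kappa)\xi_4,\ \ 0\big).
\end{equation}
This is the linearization of the dust equations in the variables of the next section. Its growing mode is a shift of the collapse time. That mode grows like $1/\sigma$, as does $w$.

\begin{lemma}[The flow preserves the classes $S_j$]\label{lem-lin}
Let $E,E^0\in S_j$ be independent of $\vartheta$. The solution of $\sigma\del_t\xi=\mathbf L\xi+E$ with $\xi=E^0$ at $t=0$ belongs to $S_j$.
\end{lemma}

\begin{proof}
By \eqref{coef}, $\mathbf L=\mathbf L_\infty+O(z)$, where $\mathbf L_\infty$ corresponds to $\kappa=-2/3$ and $\nu=2/9$. The block of $\mathbf L_\infty$ acting on $(\xi_1,\xi_2)$ has trace $1/3$ and determinant $-2/3$. Hence $\mathbf L_\infty$ is diagonalizable, with eigenvalues $1$, $-2/3$, $-1/3$, and $0$. Since $\int z\sigma^{-1}dt\leq3/2$, Gronwall's inequality in an eigenbasis bounds the propagator from $t'$ to $t\geq t'$ by $C\sigma(t')/\sigma(t)$. As $f$ does not depend on time, Duhamel's formula gives
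\[
|\xi(t)|\lesssim\mu^{\delta-j}\frac f{\sigma(t)}\Big(1+\int_0^t\frac{dt'}{\sigma(t')}\Big)\lesssim\mu^{\delta-j}\,w\log\mu
\]
for every $\delta>0$. Now apply powers of $y\del_y$ to $\del_t\xi=\sigma^{-1}(\mathbf L\xi+E)$. We get the same equation, with additional sources in which lower derivatives of $\xi$ have coefficients in $S(1)$. Each derivative therefore costs one more logarithm, which is absorbed by changing $\delta$. The time derivatives are read from the equation.
\end{proof}

\section{Approximate solutions of arbitrary order}\label{sec5}

\subsection{The normalized system}

We write the unknowns of \eqref{lag} as
\begin{equation}\label{ansatz}
\begin{gathered}
r=r_0(1+\xi_1),\qquad V=V_0+\frac{r_0}\sigma\xi_2,\qquad m=m_0(1+\xi_3),\qquad \Gamma=\Gamma_0+\frac{r_0}\sigma\xi_4,\\
\phi-i\Pi=\frac\Lambda\sigma\,e^{i\vartheta}Z,\qquad Z=\chi+\xi_5,
\end{gathered}
\end{equation}
with $\vartheta=t$. The factor $\Lambda$ accounts for the compression of volume:
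\begin{equation}\label{Lambda}
\Lambda:=\frac{\sigma Ay}{r\,r_y^{1/2}}=AT_*\,\beta(z)^{-3/2}(1+\xi_1)^{-1}\big(b(1+\xi_1)+y\del_y\xi_1\big)^{-1/2}.
\end{equation}
Our initial data correspond to $\xi=0$. We also set
\[
\Ps:=\sigma r_0P,\qquad \Ds:=\sigma r_0^2\Big(DP+\frac{2\Gamma P}r\Big),\qquad \Theta:=\sigma\Big(\frac{V_y}{r_y}+\frac{2V}r\Big).
\]
For $\zeta=\phi-i\Pi$, the last line of \eqref{lag} reads
\[
\dot\zeta=i\zeta+\tfrac12(h+2k)(\bar\zeta-\zeta)+i\big(U'(\phi)-\phi-DP-2\Gamma P/r\big),
\]
and $\dot r=V$ gives $\sigma\del_t\log(\Lambda/\sigma)=-\Theta/2$. Hence \eqref{lag} is equivalent to
\begin{equation}\label{xi}
\begin{aligned}
\sigma\dot\xi_1&=\xi_2-\kappa\xi_1,\\
\sigma\dot\xi_2&=-(1+\kappa)\xi_2-\nu\Big(\frac{1+\xi_3}{(1+\xi_1)^2}-1\Big)-(1+\xi_1)\,\sigma^2p,\\
\sigma\dot\xi_3&=\frac{(1+\xi_1)^2}\nu\Big(\frac\sigma{r_0^2}\,\Gamma(\sigma\Pi)\Ps-(\kappa+\xi_2)\,\sigma^2p\Big),\\
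\sigma\dot\xi_4&=-(1+\kappa)\xi_4-\frac{1+\xi_1}{r_0}(\sigma\Pi)\Ps,\\
\sigma\dot\xi_5&=\frac\Theta2e^{-2i\vartheta}\bar Z+\frac{(1+\xi_1)(\sigma\Pi)\Ps}{2\sigma\Gamma}\big(e^{-2i\vartheta}\bar Z-Z\big)+\frac{ie^{-i\vartheta}}\Lambda\Big(\sigma^2\big(U'(\phi)-\phi\big)-\frac\sigma{r_0^2}\Ds\Big).
\end{aligned}
\end{equation}
For some smooth functions $U_1,U_2$, Taylor's formula gives
\begin{equation}\label{taylor}
\begin{aligned}
\sigma^2p&=-\tfrac12\Lambda^2\,\mathrm{Re}\big(e^{2i\vartheta}Z^2\big)+\tfrac12r_0^{-2}\Ps^2+\sigma^{-1}(\sigma\phi)^3U_1(\phi),\\
\sigma^2\big(U'(\phi)-\phi\big)&=\tfrac12U'''(0)\Lambda^2\big(\mathrm{Re}(e^{i\vartheta}Z)\big)^2+\sigma^{-1}(\sigma\phi)^3U_2(\phi).
\end{aligned}
\end{equation}

We now treat $\vartheta$ as an independent variable and split the right-hand side of \eqref{xi} as
\[
\mathbf L\xi+\mathbf Q(\xi)+\mathbf O(\xi)+\mathbf G(\xi).
\]
The matrix $\mathbf L$ is \eqref{L}, and $\mathbf Q$ is the nonlinear part of the term containing $\nu$ in the second equation. The {\it oscillatory part} $\mathbf O$ collects $\frac12\Theta e^{-2i\vartheta}\bar Z$ and the contributions of the first term in each line of \eqref{taylor}. All other terms go into $\mathbf G$.

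We call $\xi(t,y,\vartheta)$ {\it admissible} if $\xi\in S_1$ and
\begin{equation}\label{adm}
\del_y\xi=0\ \text{ and }\ \xi_4=0\quad\text{for }y\leq\ell,\qquad\qquad \xi=0\quad\text{for }y\geq R/2 .
\end{equation}

\begin{lemma}[Structure of the nonlinearities]\label{lem-str}
Let $\xi,\xi'$ be admissible, with $\xi'\in S_j$. Then $\mathbf Q(\xi)$, $\mathbf O(\xi)$, $\mathbf G(\xi)$ satisfy \eqref{adm}, and:
\begin{itemize}
\item[(a)] $\mathbf O(0)\in S(1)$ has zero mean in $\vartheta$, and $\mathbf G(0)\in S_1$.
\item[(b)] $\mathbf Q(\xi+\xi')-\mathbf Q(\xi)$ and $\mathbf G(\xi+\xi')-\mathbf G(\xi)$ belong to $S_{j+1}$.
\item[(c)] $\mathbf O(\xi+\xi')-\mathbf O(\xi)$ belongs to $S_j$. If $\xi'$ is independent of $\vartheta$, its mean belongs to $S_{j+1}$.
\end{itemize}
\end{lemma}

\begin{proof}
Call an expression {\it regular} if it is a smooth function of finitely many elements of $S(1)$ and of finitely many $(y\del_y)^l\xi$. It then lies in $S(1)$, and it changes by an element of $S_j$ when $\xi'$ is added to $\xi$. By Lemma~\ref{lem-w}, the quantities $\Gamma^{\pm1}$, $\Lambda^{\pm1}$, $\Theta$, $\phi$, $\sigma\phi$, $\sigma\Pi$, $\Ps$, $\Ds$ are regular.

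\smallskip
1. {\bf Core and exterior.} For $y\leq\ell$ the functions $\Lambda,\Theta,\phi,\Pi$ are independent of $y$, so $\Ps=\Ds=0$. The coefficients $r_0$ and $\Gamma$, which do depend on $y$ there, appear in \eqref{xi}--\eqref{taylor} only in products with $\Ps$ or $\Ds$. For $y\geq R/2$ we have $\xi=0$ and $Z=0$. This proves \eqref{adm} for the three terms.

\smallskip
2. {\bf Spatial derivatives carry the weight $w$.} By \eqref{Lambda} and Lemma~\ref{lem-w} we have $\sigma\phi\in S^\sharp$. Therefore
\[
\sigma y\del_y\phi=y\del_y(\sigma\phi)-(yT_*'/\sigma)\,\sigma\phi\in S(w).
\]
Since $r_0D$ is a regular multiple of $y\del_y$, we get $\Ps,\Ds\in S(w)$.

\smallskip
3. {\bf The terms $\mathbf G$ and $\mathbf Q$.} Each term of $\mathbf G$ is a regular expression multiplied either by $\sigma^{-1}$, or by one of
\[
\sigma r_0^{-2}\Ps,\qquad \sigma r_0^{-2}\Ds,\qquad r_0^{-1}\Ps,\qquad r_0^{-2}\Ps .
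\]
Terms of the second kind vanish for $y\leq\ell$. The claims on $\mathbf G$ thus follow from \eqref{small} and Step 2. The claim on $\mathbf Q$ holds because $\mathbf Q$ vanishes to second order and $S_1S_j\subset S_{j+1}$.

\smallskip
4. {\bf The term $\mathbf O$.} By inspection, $\mathbf O=\sum_{0<|l|\leq3}e^{il\vartheta}\mathbf O_l$, where the $\mathbf O_l$ are regular and depend on $\vartheta$ only through $\xi$. This gives (a) and the first part of (c). Modulo $S_1S_j$, the difference in (c) equals $\sum_le^{il\vartheta}\mathbf O_l'(0)\xi'$, which has zero mean when $\xi'$ is independent of $\vartheta$.
\end{proof}

\subsection{Construction of the correctors}

The defect of $\xi(t,y,t)$ in \eqref{xi} is the value at $\vartheta=t$ of
\[
\Pcal(\xi):=\sigma(\del_t+\del_\vartheta)\xi-\mathbf L\xi-\mathbf Q(\xi)-\mathbf O(\xi)-\mathbf G(\xi).
\]

\begin{proposition}[Expansion to all orders]\label{prop-wkb}
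For every $J\geq1$ there is an admissible $\xi$ with $\xi(0,y,0)=0$ and $\Pcal(\xi)\in S_J$. The symbol constants depend on $J$.
\end{proposition}

\begin{proof}
Write $E=\overline E+\widetilde E$ for the splitting of a function into its mean in $\vartheta$ and the rest. Suppose that $\xi$ is admissible, vanishes at $t=\vartheta=0$, and that $E=\Pcal(\xi)$ satisfies
\begin{equation}\label{ind}
\overline E\in S_j,\qquad \sigma^{-1}\widetilde E\in S_j .
\end{equation}
This holds for $j=1$ and $\xi=0$, by Lemma~\ref{lem-str}(a) and $\sigma^{-1}\leq w/\mu$.

\smallskip
1. {\bf Oscillating corrector.} Let $\xi':=-\sigma^{-1}\del_\vartheta^{-1}\widetilde E\in S_j$, where $\del_\vartheta^{-1}$ is the primitive with zero mean. Then $\sigma\del_\vartheta\xi'$ cancels $\widetilde E$, while $\sigma\del_t\xi'$ and $\mathbf L\xi'$ are in $S_j$. By Lemma~\ref{lem-str}, $E':=\Pcal(\xi+\xi')\in S_j$.

\smallskip
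2. {\bf Mean corrector.} Let $\xi''(t,y)$ solve
\[
\sigma\del_t\xi''=\mathbf L\xi''-\overline{E'},\qquad \xi''(0,y)=-\xi'(0,y,0).
\]
By Lemma~\ref{lem-lin}, $\xi''\in S_j$. By Lemma~\ref{lem-str}(b)--(c), $E'':=\Pcal(\xi+\xi'+\xi'')$ lies in $S_j$, and its mean lies in $S_{j+1}$.

\smallskip
3. {\bf Induction.} Both correctors satisfy \eqref{adm}, since their sources do, $\sigma$ and $\mathbf L$ are independent of $y$ in the core, and the fourth component of $\mathbf L$ is decoupled. Their sum vanishes at $t=\vartheta=0$. As $\sigma^{-1}\lesssim\mu^{-1}$, the new defect $E''$ satisfies \eqref{ind} with $j+1$ in place of $j$. We stop after $J$ steps.
\end{proof}

\subsection{Passing to areal coordinates}

Given such a $\xi$, we set $\vartheta=t$ in \eqref{ansatz}, extend $\xi$ by zero for $y\geq R$, and mark the resulting functions with a hat. The map $y\mapsto\widehat r(t,y)$ is a diffeomorphism of $[0,+\infty)$, which is linear for $y\leq\ell$. Hence \eqref{defs} and \eqref{udef} define a smooth function $\uh$ on $[0,t_f]\times\RR^3$. It takes the exact initial data at $t=0$, and for $y\geq R/2$ it is given by $(r_0,V_0,M,\Gamma_0,0,0)$. We set
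\[
H(t):=(T-t)^{-1}.
\]

\begin{proposition}[Approximate solution]\label{prop-app}
There is a constant $C_0$ with the following property. For every $N$ one can choose $J$ such that, for all $\mu\geq\mu_0(N)$ and $0\leq t\leq t_f$,
\begin{equation}\label{hatb}
\jap x^{|\alpha|}|\del_x^\alpha\uh|\leq C_0\min\big(H(t),\jap x^{-1}\big)\quad(|\alpha|\leq4),\qquad\quad \widehat\Gamma=1+o(1),
\end{equation}
and $\uh$ solves \eqref{sym} up to an error $\Ecal\in\bigcap_jH^j(\RR^3)$ with $\|\Ecal(t)\|_{H^3}\leq\mu^{-N}$.
\end{proposition}

It is essential that $C_0$ does not depend on $N$.

\begin{proof}
1. {\bf Bounds in the cloud.} Let $\ell\leq y\leq R$. Each component of $\sigma\uh$ in the radial frame is a regular expression. For $\vec\gamma$ this uses $1-\Gamma_0\in S(m_0/y)$ and $m_0/y\leq m_0/r_0=\nu r_0^2/\sigma^2\lesssim r_0/\sigma$. For $\mu$ large in terms of $J$, the finitely many $(y\del_y)^l\xi$ that occur in \eqref{hatb} are at most $\mu^{-1/2}$, so the resulting constants are independent of $J$. The operator $r\del_r$ is a regular multiple of $y\del_y$. Since $\mu\lesssim\widehat r\lesssim\sigma$ and $\sigma\gtrsim T-t$, we obtain \eqref{hatb}.

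\smallskip
2. {\bf Bounds in the core and the exterior.} For $y\leq\ell$, the scalar components are constant in $x$ and $\vec P=0$. Also $\vec\gamma=\big(1-(1-c|x|^2)^{1/2}\big)|x|^{-2}x$ for some $c=c(t)$ with $c\,\widehat r(t,\ell)^2=2m_0(\ell)/\ell=o(1)$. So the bounds in the core follow from those at $y=\ell$. For $y\geq R$, the ratio $t/T_*$ stays away from $1$, by Lemma~\ref{lem-data}. Hence $r_0\approx y$ and $b\approx1$, and $\uh$ and its $y\del_y$-derivatives are $O(T_*^{-1}+My^{-2})=O(T_*^{-1})$. It remains to note that $T_*\approx y^{3/2}M^{-1/2}\gtrsim\max(T,y)$.

\smallskip
3. {\bf The error.} Call a function {\it negligible} if, on $\ell/2\leq y\leq R$, its derivatives of order $j$ in $(t,y)$ are $O(\mu^{C_j-J})$, with exponents $C_j$ independent of $J$. On this region, the hatted unknowns and the inverses of $\widehat r$, $\widehat r_y$, $\widehat\Gamma$, together with their derivatives, are bounded by powers of $\mu$ independent of $J$. Thus Proposition~\ref{prop-wkb} implies that \eqref{lag} holds up to negligible errors. The constraints $C_1,C_2$ vanish at $t=0$. Integrating \eqref{id1} over a time at most $T\approx\mu^{n+1}$, we see that first $C_1$ and then $C_2$ is negligible. By \eqref{id2}, the equations \eqref{eul} hold up to negligible errors, with
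\[
\widehat W:=\frac{\widehat m}{\widehat r^{\,3}}=\Acal\Big[F(x,\uh)+\frac{C_2}{\widehat r^{\,2}\widehat\Gamma}\Big]
\]
in place of $W$. Here we also used that the dot differs from $D_t$ by $\varepsilon_1\,x\cdot\nabla$, where $\varepsilon_1:=(\del_t\widehat r-\widehat V)/\widehat r$ is negligible.

These errors and $C_2$ vanish for $y\geq R/2$. In the core, the errors in the scalar equations, as well as $\varepsilon_1$ and $C_2/(\widehat r^{\,2}\widehat\Gamma)=3\widehat W-\widehat\rho$, are constant in $x$. They are therefore controlled by their values at $y=\ell$. The error for $\vec P$ is zero there, and the error for $\vec\gamma$ is $-\varepsilon_1(1+x\cdot\nabla)\vec\gamma$. Since $\Acal$ is bounded on $H^j$, we conclude that $\|\Ecal\|_{H^3}=O(\mu^{C-J})$ with an exponent $C$ independent of $J$. We choose $J>N+C$.
\end{proof}

\section{Formation of trapped surfaces}\label{sec6}

\subsection{Main energy estimate}

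Consider now the maximal development of the data \eqref{data1}--\eqref{data2}. Let $[0,t_1)\subset[0,t_f]$ be an interval on which the Gaussian coordinates are regular and $\Gamma>0$, and set $Y:=\ub-\uh$. Then $Y(0)=0$.

Outside the causal future of $\{y\leq R/2\}$ we have $\phi=0$, so \eqref{lag} gives $(r,V,m,\Gamma)=(r_0,V_0,M,\Gamma_0)$. Along the boundary of that future, $dr/dt=V_0+\Gamma_0\leq1$. Hence $Y$ is supported in $|x|\leq R+T\leq2T$.

\begin{proposition}[Stability with polynomial loss]\label{prop-en}
There is a constant $C_*$, independent of $N$ and of $\mu\geq\mu_0(N)$, such that the bound $\|Y\|_{H^3}\leq T^{-3}$ on $[0,t_1)$ implies
\begin{equation}\label{gron}
\|Y(t)\|_{H^3}\leq T^{C_*+1}\mu^{-N}\qquad\text{on }[0,t_1).
\end{equation}
\end{proposition}

\begin{proof}
In this proof, constants depend only on $C_0$ and $U$. Denote by $Y_k$ and $Y_\gamma$ the components of $Y$ corresponding to $k$ and $\vec\gamma$. From \eqref{sym},
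\begin{equation}\label{diff}
\begin{aligned}
\del_tY+k\,x\cdot\nabla Y-\Gamma B^i\del_iY-B^0Y={}&-Y_k\,x\cdot\nabla\uh-(x\cdot Y_\gamma)B^i\del_i\uh+Q(\ub)-Q(\uh)\\
&+\mathbf e\,\Acal\big[F(x,\ub)-F(x,\uh)\big]-\Ecal .
\end{aligned}
\end{equation}
The assumption on $Y$ and its support give
\begin{equation}\label{xY}
\|\jap xY\|_{H^3}\lesssim T^{-2}\leq H(t).
\end{equation}
In particular $\Gamma=1+o(1)$. We apply $\del^\alpha$ with $|\alpha|\leq3$ to \eqref{diff}, multiply by $\del^\alpha Y$, and integrate. Recall that $H^3(\RR^3)$ is an algebra contained in $W^{1,\infty}$.

\smallskip
1. {\bf Principal part.} The term $B^0Y$ contributes nothing. Each coefficient $kx^i$ or $\Gamma$ is the sum of a hatted coefficient, whose gradient is $O(H)$ in $W^{2,\infty}$ by \eqref{hatb}, and of a term which is $O(H)$ in $H^3$ by \eqref{xY}. Integration by parts and the standard commutator estimate therefore bound these contributions by $CH\|Y\|_{H^3}^2$.

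\smallskip
2. {\bf Local source terms.} By \eqref{hatb}, $\uh$ and $x^j\del_i\uh$ are $O(H)$ in $W^{3,\infty}$. Since $Q'(0)=0$, the terms in the first line on the right of \eqref{diff} have $H^3$ norm at most $C(H+\|Y\|_{H^3})\|Y\|_{H^3}\lesssim H\|Y\|_{H^3}$.

\smallskip
3. {\bf Nonlocal term.} By \eqref{hatb}, $\jap x\uh$ is bounded in $W^{3,\infty}$. The expression \eqref{W} then shows that $\del_\ub F(x,\uh)$ is $O(H)$ in $W^{3,\infty}$. Every higher-order term in $F(x,\ub)-F(x,\uh)$ is the product of $Y$, a further factor $Y$ or $xY$, and a function bounded in $W^{3,\infty}+H^3$. By \eqref{xY} and the boundedness of $\Acal$, the nonlocal term is $O(H\|Y\|_{H^3})$ in $H^3$.

\smallskip
4. {\bf Conclusion.} We have shown that
\[
\frac d{dt}\|Y\|_{H^3}\leq\frac{C_*}{T-t}\|Y\|_{H^3}+\mu^{-N}.
\]
The Gronwall factor is at most $(T/(T-t_f))^{C_*}\leq T^{C_*}$, and \eqref{gron} follows.
\end{proof}

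\subsection{Closing the bootstrap argument}

\begin{proof}[Proof of Theorem~\ref{thm-expl}]
The first assertion was proved in Lemma~\ref{lem-data}. Fix $N>(n+1)(C_*+4)$ and take $\mu$ large.

\smallskip
1. {\bf Existence up to $t_f$.} Let $t_1\leq t_f$ be maximal such that, on $[0,t_1)$, the Gaussian coordinates are regular, $\Gamma>0$, and $\|Y\|_{H^3}\leq T^{-3}$. We have $t_1>0$ by local existence, since the solution is explicit outside a compact set. As $T\approx\mu^{n+1}$, Proposition~\ref{prop-en} improves the bound to $\frac12T^{-3}$, and $\Gamma$ stays close to $1$.

For fixed $\mu$, the same computation in $H^j$, with Moser's inequalities, gives $\frac d{dt}\|Y\|_{H^j}\leq C_{j,\mu}(1+\|Y\|_{H^j})$ for all $j\geq3$. Hence $\ub$, and with it the metric and the flow of $D_t$, extends smoothly to $t=t_1$. The coordinate speed of light is bounded, so all slices are Cauchy hypersurfaces. Local existence from the slice $t=t_1$ continues the solution and the Gaussian coordinates. By maximality $t_1=t_f$, and the slice $t=t_f$ belongs to the development. The second assertion now follows from \eqref{hatb} and \eqref{xY}.

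\smallskip
2. {\bf The trapped sphere.} At $(t,y)=(t_f,\ell)$ we have $\sigma=\mu/20$ and $m_0=U(A)\ell^3/3=(1+o(1))\mu/6$. The dust shell reaches the center after the time $\sigma$, and its speed at radius $s$ is at most $(2m_0/s)^{1/2}$. Therefore $\sigma\geq\frac23r_0^{3/2}(2m_0)^{-1/2}$, that is,
\[
r_0^3\leq\tfrac92m_0\sigma^2\leq m_0^3 .
\]
It follows that $V_0^2=2m_0/r_0-2m_0/\ell\geq2-o(1)$, and we know that $V_0<0$. Consider the sphere $|x|=\widehat r(t_f,\ell)\approx\mu$ in the slice $t=t_f$. On it, \eqref{ansatz}, \eqref{small}, and \eqref{xY} give $V=V_0+o(1)$ and $\Gamma=1+o(1)$. Thus
\[
V-\Gamma<V+\Gamma\leq1-\sqrt2+o(1)<0,
\]
and the sphere is trapped.
\end{proof}

\subsection{Genericity of collapse}\label{sec63}

For $\bar g=\psi^4\delta$, the constraint \eqref{ham} reads $-\Delta\psi=\frac14|\nabla\phi_0|^2\psi+\frac12U(\phi_0)\psi^5$. We solve it in the form
\begin{equation}\label{lich}
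\psi=1+\frac1{4\pi|x|}*\Big(\frac14|\nabla\phi_0|^2\psi+\frac12U(\phi_0)\psi^5\Big).
\end{equation}
For $\phi_0\in\mathcal B$, the functions $|\nabla\phi_0|^2$ and $U(\phi_0)$ are $O(\eps_0^2)$ in $L^{q/2}\cap L^\infty$. Since $q<3$, the kernel lies in $L^1+L^{q/(q-2)}$. For small $\eps_0$, the right-hand side of \eqref{lich} is thus a contraction on the continuous functions with $|\psi-1|\leq1/2$. Its fixed point $\psi[\phi_0]$ commutes with translations and depends continuously on $\phi_0$ in the uniform norm. By interior elliptic estimates, it is smooth and depends continuously on $\phi_0$ in $C^\infty_{\rm loc}$.

\begin{proof}[Proof of Corollary~\ref{cor}]
Openness follows from this continuity and Cauchy stability. We prove density.

\smallskip
1. {\bf The cloud in isotropic coordinates.} The metric \eqref{data2} equals $\psi^4\delta$ in terms of the radius
\[
\varrho:=y\exp\Big(-\int_y^\infty\big(\Gamma_0^{-1}(s)-1\big)\frac{ds}s\Big),\qquad \psi^2=\frac y\varrho=1+O(A^2R^2).
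\]
Let $\phi^\sharp$ be the field \eqref{data1} in these coordinates. It is supported in $\varrho\leq R$ and its derivatives are $O(A)$, so $\|\phi^\sharp\|_{W^{j,q}}\lesssim AR^{3/q}$ for every $j$. Since $q>2$, this is $o(1)$ once $n$ is large. By uniqueness, $\psi=\psi[\phi^\sharp]$. So there are compactly supported collapsing fields $\phi^\sharp$ arbitrarily close to $0$ in $W^{\infty,q}$.

\smallskip
2. {\bf Adding a distant cloud.} Compactly supported functions are dense in $\mathcal B$. Let $\phi^\flat$ be one of them, and choose $\phi^\sharp$ so small that all the functions $\phi^\flat+\phi^\sharp(\cdot-d)$, $d\in\RR^3$, lie in a prescribed neighborhood of $\phi^\flat$ in $\mathcal B$. Set $\psi_d:=\psi[\phi^\flat(\cdot+d)+\phi^\sharp]$. As $|d|\to+\infty$, the functions $\psi_d$ are bounded in $C^\infty_{\rm loc}$, and the contribution of $\phi^\flat(\cdot+d)$ to \eqref{lich} is $O(1/|d|)$ on compact sets. Every limit point therefore solves \eqref{lich} for $\phi^\sharp$, and so $\psi_d\to\psi[\phi^\sharp]$ in $C^\infty_{\rm loc}$. By Cauchy stability, the field $\phi^\flat+\phi^\sharp(\cdot-d)$ produces a trapped surface when $|d|$ is large.
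\end{proof}

\appendix

\section{Proof of the constraint identities}\label{app}

\begin{proof}[Proof of Lemma~\ref{lem-id}]
Set $I:=\Pi P$ and $\theta:=h+2k$. By \eqref{lag} and \eqref{defs} we have $\del_t\log(r_y/\Gamma)=h$. Hence $[\del_t,D]=-hD$, which gives $\dot P=D\Pi-hP$. We also have $Dr=\Gamma$, $DV=h\Gamma-rI$, and $\rho+p=\Pi^2+P^2$. The equations for $\phi,\Pi,P$ give the balance laws
\[
\dot\rho=DI+\frac{2\Gamma I}r-\theta\Pi^2-hP^2,\qquad \dot I=Dp+\frac{2\Gamma P^2}r-(\theta+h)I .
\]
For the first constraint,
\[
\dot C_1=-2V\Big(\frac m{r^2}+rp\Big)+2r\Gamma I-2r(\Gamma I-pV)+\frac{2mV}{r^2}=0 .
\]
For the second one, put $\Xi:=\Gamma DI-VDp+2\Gamma^2I/r-\theta\Gamma p$. Then
\[
r^{-2}D\dot m=\Xi+I\,(D\Gamma+rp),\qquad
r^{-2}(\del_t+h)\big(r^2(\rho\Gamma-VI)\big)=\Xi+I\Big(hV-r\rho+\frac m{r^2}+rp\Big).
\]
Subtracting, we find $\dot C_2+hC_2=r^2IC_3$, where $C_3:=D\Gamma-hV+r\rho-m/r^2$. Direct differentiation gives $DC_1=-2\Gamma C_3-2C_2/r$, so that
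\[
\dot C_2+\Big(h+\frac{rI}\Gamma\Big)C_2=-\frac{r^2I}{2\Gamma}DC_1 .
\]
Since $h+rI/\Gamma=\del_t\log(r_y/\Gamma^2)$, this is \eqref{id1}. Finally, we differentiate $h\Gamma=DV+rI$ in time. The terms $rDp$ cancel, and we obtain
\[
\Gamma\dot h=\Gamma\Big(-h^2+\frac{2m}{r^3}-p+2P^2\Big)-VI-\frac{Dm}{r^2}.
\]
Substituting $Dm=C_2+r^2(\rho\Gamma-VI)$ gives \eqref{id2}. Each step substitutes an equation of \eqref{lag}, or its first derivative, into a polynomial in the quantities listed in the lemma. This proves the last assertion.
\end{proof}

\small
\begin{thebibliography}{99}

\bibitem{AR} {\sc H. Andr\'easson and G. Rein,} Oppenheimer-Snyder type collapse for a collisionless gas, Comm. Math. Phys. 406 (2025).

\bibitem{Bieri} {\sc L. Bieri,} An extension of the stability theorem of the Minkowski space in general relativity, J. Differential Geom. 86 (2010), 17--70.

\bibitem{BW} {\sc P. Bizo\'n and A. Wasserman,} On existence of mini-boson stars, Comm. Math. Phys. 215 (2000), 357--373.

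\bibitem{BCG} {\sc P.R. Brady, C.M. Chambers, and S.M.C.V. Gon\c calves,} Phases of massive scalar field collapse, Phys. Rev. D 56 (1997), R6057.

\bibitem{CBG} {\sc Y. Choquet-Bruhat and R. Geroch,} Global aspects of the Cauchy problem in general relativity, Comm. Math. Phys. 14 (1969), 329--335.

\bibitem{Chr91} {\sc D. Christodoulou,} The formation of black holes and singularities in spherically symmetric gravitational collapse, Comm. Pure Appl. Math. 44 (1991), 339--373.

\bibitem{Chr09} {\sc D. Christodoulou,} {\sl The formation of black holes in general relativity,} European Mathematical Society, Z\"urich, 2009.

\bibitem{CK} {\sc D. Christodoulou and S. Klainerman,} {\sl The global nonlinear stability of the Minkowski space,} Princeton University Press, 1993.

\bibitem{FS} {\sc G. Fournodavlos and J. Smulevici,} The initial boundary value problem for the Einstein equations with totally geodesic timelike boundary, Comm. Math. Phys. 385 (2021), 1615--1653.

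\bibitem{GM} {\sc S.M.C.V. Gon\c calves and I.G. Moss,} Black hole formation from massive scalar fields, Class. Quantum Grav. 14 (1997), 2607--2615.

\bibitem{Grenier} {\sc E. Grenier,} On the nonlinear instability of Euler and Prandtl equations, Comm. Pure Appl. Math. 53 (2000), 1067--1091.

\bibitem{HE} {\sc S.W. Hawking and G.F.R. Ellis,} {\sl The large scale structure of space-time,} Cambridge University Press, 1973.

\bibitem{IP} {\sc A.D. Ionescu and B. Pausader,} {\sl The Einstein-Klein-Gordon coupled system: global stability of the Minkowski solution,} Ann. of Math. Stud. 213, Princeton University Press, 2022.

\bibitem{LM16} {\sc P.G. LeFloch and Y. Ma,} The global nonlinear stability of Minkowski space for self-gravitating massive fields. The wave-Klein-Gordon model, Comm. Math. Phys. 346 (2016), 603--665.

\bibitem{LM18} {\sc P.G. LeFloch and Y. Ma,} {\sl The global nonlinear stability of Minkowski space for self-gravitating massive fields,} World Scientific, Singapore, 2018.

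\bibitem{LM24} {\sc P.G. LeFloch and Y. Ma,} Nonlinear stability of self-gravitating massive fields, Ann. PDE 10 (2024). ArXiv:1712.10045.

\bibitem{LOT} {\sc P.G. LeFloch, J. Oliver, and Y. Tsutsumi,} Boundedness of the conformal hyperboloidal energy for a wave-Klein-Gordon model, Preprint ArXiv, December 2022.

\bibitem{LY} {\sc J. Li and P. Yu,} Construction of Cauchy data of vacuum Einstein field equations evolving to black holes, Ann. of Math. 181 (2015), 699--768.

\bibitem{LR} {\sc H. Lindblad and I. Rodnianski,} The global stability of Minkowski space-time in harmonic gauge, Ann. of Math. 171 (2010), 1401--1477.

\bibitem{MS} {\sc C.W. Misner and D.H. Sharp,} Relativistic equations for adiabatic, spherically symmetric gravitational collapse, Phys. Rev. 136 (1964), B571--B576.

\bibitem{OCP} {\sc H. Okawa, V. Cardoso, and P. Pani,} Collapse of self-interacting fields in asymptotically flat spacetimes: do self-interactions render Minkowski spacetime unstable?, Phys. Rev. D 89 (2014), 041502. ArXiv:1311.1235.

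\bibitem{OS} {\sc J.R. Oppenheimer and H. Snyder,} On continued gravitational contraction, Phys. Rev. 56 (1939), 455--459.

\bibitem{Penrose} {\sc R. Penrose,} Gravitational collapse and space-time singularities, Phys. Rev. Lett. 14 (1965), 57--59.

\bibitem{Penston} {\sc M.V. Penston,} Dynamics of self-gravitating gaseous spheres III, Mon. Not. R. Astron. Soc. 144 (1969), 425--448.

\bibitem{Ringstrom} {\sc H. Ringstr\"om,} {\sl The Cauchy problem in general relativity,} European Mathematical Society, Z\"urich, 2009.

\bibitem{Shen1} {\sc D. Shen,} Global stability of Minkowski spacetime with minimal decay, Preprint ArXiv:2310.07483.

\bibitem{Shen2} {\sc D. Shen,} Global stability of Minkowski spacetime with borderline decay, Preprint ArXiv:2611.36865.

\bibitem{Tolman} {\sc R.C. Tolman,} Effect of inhomogeneity on cosmological models, Proc. Natl. Acad. Sci. USA 20 (1934), 169--176.

\bibitem{Wang} {\sc Q. Wang,} An intrinsic hyperboloid approach for Einstein Klein-Gordon equations, J. Differential Geom. 115 (2020), 27--109.

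\end{thebibliography}
\end{document}
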